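\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\tr}{\triangleright}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ov}{\overline}

\begin{document}

\title{Positive invariants of knotted surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Do surfaces in $\R^4$ have quantum invariants other than weighted counts of quandle colourings? We settle this question for unitary and for semisimple theories. An isotopy invariant of closed oriented surfaces is multiplicative and reflection positive if and only if it is a sum over the colourings by a finite quandle, weighted by a positive Euler characteristic term and a unitary character of coloured bordism. The same formula, with complex weights, holds for every symmetric monoidal link homology whose unknot algebra is semisimple, and the space such a theory assigns to a link has a basis indexed by colourings. We then show that no unitary functor on links and cobordisms, monoidal or not and of any dimension, distinguishes exotic surfaces in the $4$--ball or the $4$--sphere. There is also a nontrivial ribbon $2$--knot which none of these theories distinguishes from the unknot.
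\end{abstract}

\section{Introduction}

First some conventions. Links and surfaces are smooth, compact and oriented, and may be disconnected or empty. Let $\LL$ be the category whose objects are links in $\R^3$ and whose morphisms $S\colon L\to L'$ are cobordisms in $\R^3\times[0,1]$, up to isotopy relative to the boundary. A morphism $\emptyset\to L$ is a \emph{filling} of $L$. It may be viewed as a surface in $B^4$, and a filling of $\emptyset$ as a closed surface in $\R^4$ or $S^4$.

Split union $\sqcup$ makes $\LL$ symmetric monoidal. For closed surfaces it agrees with composition. Reflecting the last coordinate turns $S\colon L\to L'$ into $\ov S\colon L'\to L$. The reversed mirror image $L^*$ is dual to $L$, by means of the bent cylinders
\[
\eta\colon\emptyset\to L\sqcup L^*,\qquad \ev\colon L^*\sqcup L\to\emptyset .
\]

An \emph{invariant} is a complex valued function $Z$ on isotopy classes of closed surfaces, extended linearly to formal combinations. It is \emph{multiplicative} if $Z(\emptyset)=1$ and $Z(F\sqcup F')=Z(F)Z(F')$. It is \emph{positive} (that is, reflection positive) if for every link $L$ the sesquilinear form
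\begin{equation}\label{pairing}
\langle F,F'\rangle=Z(\ov{F'}\circ F)
\end{equation}
on combinations of fillings of $L$ is positive semidefinite.

Invariants come from functors, of which we consider two kinds. A \emph{unitary functor} is any functor $\HH$ from $\LL$ to Hilbert spaces and bounded operators with $\HH(\ov S)=\HH(S)^*$. It need not be monoidal or finite dimensional. A \emph{link theory} is a symmetric monoidal functor $V$ from $\LL$ to finite dimensional complex super vector spaces; ordinary vector spaces are a special case. If $U$ is the unknot, the standard discs and pairs of pants make $A=V(U)$ a supercommutative Frobenius algebra. We call $V$ \emph{semisimple} if $A$ is a semisimple algebra.

One dimension lower, unitary and semisimple data give a large supply of link invariants, among them the values of the Jones polynomial at roots of unity. The work of Kapranov and Voevodsky \cite{KV}, Crane and Frenkel \cite{CF}, and Baez and Langford \cite{BL} raised the problem of finding a comparable supply in dimension four. For surfaces, the standard examples of this kind are weighted counts of colourings \cite{CJKLS,FRS,No}. Khovanov homology, which is not semisimple, detects exotic surfaces in $B^4$ \cite{HS}, but is insensitive to the knotting of closed surfaces \cite{Ra,Ta,GL}. We ask whether there are any unitary or semisimple theories besides the colouring counts, and whether any such theory can see smooth structure. Both answers are negative. The colouring counts are the natural place to start.

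\section{Colourings}

A \emph{quandle} is a set with an operation $\tr$ such that $a\tr a=a$ and each map $a\mapsto a\tr b$ is an automorphism. The inverse map is written $a\mapsto a\tr^{-1}b$. The \emph{orbits} are the classes of the equivalence relation generated by $a\sim a\tr b$.

Let $M$ be a compact oriented proper submanifold of codimension two in $\R^3\times[0,1]^k$. The \emph{far region}, where the $\R^3$ coordinate is large, is simply connected and serves as a base point. The fundamental quandle $Q(M)$ consists of the homotopy classes of paths in the exterior from the boundary of a tubular neighbourhood of $M$ to the far region. The element $q\tr r$ is $q$ followed by the meridian determined by $r$. A \emph{colouring} by a finite quandle $C$ is a homomorphism $\rho\colon Q(M)\to C$.

We use the following standard facts \cite{Jo,FR}. The quandle $Q(M)$ is finitely generated, and it is free for a split union of unknotted spheres. A colouring induces an action of the group of $M$ on $C$, in which the meridian of $r$ acts by $a\mapsto a\tr\rho(r)$, and $\rho$ is equivariant. The quandle of a composite or of a split union is generated by the quandles of the two pieces. Its colourings are the pairs of colourings of the pieces which agree on the common link, if there is one.

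Two coloured cobordisms with the same coloured boundary are \emph{bordant} if they are the ends of a coloured $3$--manifold in $(\R^3\times[0,1])\times[0,1]$ which is a product along that boundary. Write $\Omega(C)$ for the commutative monoid of bordism classes of closed coloured surfaces. Lemma \ref{inverse} will show that it is a group.

Let $\eps\colon C\to\C^\times$ be constant on orbits. Fix a square root of $\eps$ on each orbit, the positive one if $\eps>0$. The colours on a component $S_j$ of a coloured surface lie in one orbit, on which $\eps$ has some value $\eps_j$. Put
\[
w(S,\rho)=\prod_j\eps_j^{\chi(S_j)/2}.
\]
This is multiplicative under composition and split union. For a homomorphism $\theta\colon\Omega(C)\to\C^\times$ define
\begin{equation}\label{sum}
Z_{C,\eps,\theta}(F)=\sum_{\rho\colon Q(F)\to C}w(F,\rho)\,\theta[F,\rho].
\end{equation}
Apart from the factor $w$, these are the evaluations of the bordism invariants studied by Fenn, Rourke and Sanderson \cite{FRS} and by Nosaka \cite{No}. They include the cocycle invariants of \cite{CJKLS}.

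\begin{thm}\label{easy}
If $\eps>0$ and $|\theta|=1$, then $Z_{C,\eps,\theta}$ is multiplicative and positive.
\end{thm}

\begin{lemma}\label{inverse}
For every coloured cobordism $S\colon L\to L'$, the composites $\ov S\circ S$ and $S\circ\ov S$ are bordant to identity cylinders. Here $\ov S$ has the reflected colouring.
\end{lemma}

\begin{proof}
Make $S$ a product over neighbourhoods of $0$ and $1$. Choose a smooth function $r\colon[0,1]^2\to[0,1]$ which vanishes near three sides of the square, runs from $0$ to $1$ and back along the fourth, and has no critical values outside those neighbourhoods. A function of the distance from the midpoint of the fourth side will do. The map $(x,p)\mapsto(x,r(p))$ is transverse to $S$. The preimage of $S$, with the pulled back colouring, is a bordism from $\ov S\circ S$ to $\id_L$. For the other composite, apply this to $\ov S$.
\end{proof}

In particular $[\ov F]=-[F]$ in $\Omega(C)$.

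\begin{proof}[Proof of Theorem \ref{easy}]
Multiplicativity follows from the description of the colourings of a split union. Fix $L$. For each colouring $\sigma$ of $L$ which extends over some filling, choose one such coloured filling $G_\sigma$. If $F$ and $F'$ are coloured fillings of $(L,\sigma)$, Lemma \ref{inverse} gives
\[
[\ov{F'}\circ F]=[\ov{F'}\circ G_\sigma\circ\ov{G_\sigma}\circ F]
=[\ov{G_\sigma}\circ F]-[\ov{G_\sigma}\circ F'].
\]
For an uncoloured filling $F$ set
\[
v_\sigma(F)=\sum_{\rho|_L=\sigma}w(F,\rho)\,\theta[\ov{G_\sigma}\circ(F,\rho)].
\]
Then
\begin{equation}\label{squares}
Z_{C,\eps,\theta}(\ov{F'}\circ F)=\sum_\sigma v_\sigma(F)\,\ov{v_\sigma(F')},
\end{equation}
and this form is positive semidefinite.
\end{proof}

These invariants miss some knots altogether.

\begin{thm}\label{unknot}
There is a ribbon $2$--knot $K$ with non-cyclic group on which every invariant \eqref{sum} takes the same value as on the unknot.
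\end{thm}

\begin{proof}
We use Baumslag's group \cite{Ba}
\[
\pi=\langle a,t\mid b^{-1}ab=a^2,\ \text{where } b=t^{-1}at\rangle .
\]
It is an HNN extension of $\langle a,b\mid b^{-1}ab=a^2\rangle$, so it is not cyclic. In a finite quotient $a$ and $b$ have the same order $n$. Then $n$ divides $2^n-1$, which forces $n=1$.

Put $y=ata^{-1}$ and $z=a^{-1}ta$. The relation becomes $a=t^{-1}zt^{-1}y$. Thus $\pi$ has generators $t,y,z$ and relations $y=ata^{-1}$, $z=a^{-1}ta$, where $a$ now abbreviates this word. Join three split unknotted spheres by two tubes realising these relations, and call the resulting sphere $K$.

For any colouring of $K$ by a finite quandle, $a$ acts trivially. So the three generators have the same colour, and the colouring is constant. With a constant colouring, $K$ is bordant to the three spheres and hence to $\emptyset$. The sum \eqref{sum} is therefore $\sum_c\eps(c)$, as it is for the unknot.
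\end{proof}

\section{Semisimple theories}

Lee's deformation of Khovanov homology has a basis indexed by assignments of one of two idempotents to each component of a link \cite{Le}. Rasmussen's calculation for closed surfaces rests on this basis \cite{Ra}, and Bar-Natan and Morrison \cite{BM} derive it by placing idempotents on surfaces. We use the same device. In a general theory, however, the effect of an idempotent depends on the path along which it is brought to the surface. This dependence produces a quandle.

\begin{thm}\label{ss}
Let $V$ be a semisimple link theory. The set $C$ of minimal idempotents of $V(U)$ has a quandle structure for which the following hold.
\begin{enumerate}
\item For every link, $V(L)=\bigoplus_\sigma V(L,\sigma)$, where $\sigma$ runs over the colourings of $L$ by $C$ and each summand is one dimensional.
\item There are $\eps$ and $\theta$ such that $V(F)=Z_{C,\eps,\theta}(F)$ for every closed surface $F$.
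\end{enumerate}
\end{thm}

The odd elements of $A$ generate a nilpotent ideal, so they vanish, and $A=\bigoplus_{c\in C}\C e_c$ with orthogonal idempotents $e_c$. Let $D\colon U\to\emptyset$ be the standard disc and put $\eps(c)=V(D)(e_c)$. These numbers are nonzero because $A$ is Frobenius. The standard annulus $\emptyset\to U\sqcup U$ has value
\begin{equation}\label{neck}
\sum_c\eps(c)^{-1}\,e_c\otimes e_c .
\end{equation}

By a \emph{tube} we mean a thin $1$--handle attached to a surface compatibly with its orientation. The result of attaching several tubes depends only on the homotopy classes of their core arcs; compare \cite{Bo}. Indeed, homotopic systems of arcs in a $4$--manifold are isotopic. A tube around a given arc is specified by a path of oriented planes in the normal $\R^3$ with prescribed ends, and this path is unique up to homotopy since $S^2$ is simply connected.

Given $S\colon L\to L'$ and $q_1,\dots,q_m\in Q(S)$, form
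\[
S(q_1,\dots,q_m)\colon L\sqcup U\sqcup\dots\sqcup U\longrightarrow L'
\]
from $S\sqcup D\sqcup\dots\sqcup D$ by attaching $m$ tubes. The $i$th tube follows $q_i$ from $S$ to the far region and then runs directly to the $i$th disc. Inserting $e_{c_i}$ at the $i$th unknot gives a linear map
\[
V(S;q_1,c_1;\dots;q_m,c_m)\colon V(L)\longrightarrow V(L').
\]
We call the pairs $(q_i,c_i)$ \emph{marks}. Their order is immaterial, since $V$ is symmetric and $A$ is even. The composite, or tensor product, of two marked maps is the map of the composite, or split union, carrying both sets of marks.

\begin{lemma}\label{marks}
There are binary operations $\tr^{\pm1}$ on $C$ such that the following hold for every $S$, in the presence of any further marks.
\begin{enumerate}
\item[\rm(a)] Adding a mark $(q,c)$ and summing over $c$ leaves the map unchanged.
\item[\rm(b)] Marks $(q,a)$ and $(q,b)$ give zero if $a\neq b$, and act as one mark if $a=b$.
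\item[\rm(c)] Marks $(q,a)$, $(r,b)$ and $(q\tr^{\pm1}r,c)$ give zero unless $c=a\tr^{\pm1}b$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The sum $\sum e_c$ is the value of $\ov D$. Capping with $\ov D$ turns the tube into a finger, which retracts.

(b) Slide the foot of the second tube along the first. This identifies $S(q,q)$ with $S(q)$ preceded by a pair of pants, which multiplies $e_a$ and $e_b$.

(c) Let $I$ be the identity cylinder of $U\sqcup U$, and let $x,y$ be the standard generators of $Q(I)$. By (a) and (b), the operators $E_c=V(I;x\tr y,c)$ on $A\otimes A$ are orthogonal idempotents with sum $1$. They commute with $V(I;x,a;y,b)$, which is the projection onto the line spanned by $e_a\otimes e_b$. So exactly one $E_c$ is nonzero on this line. Define $a\tr b$ to be that $c$.

In $S(q,r)$, the generators $x$ and $y$ belonging to the two incoming unknots equal $q$ and $r$. Hence
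\[
S(q,r,q\tr r)=S(q,r)\circ\big(\id_L\sqcup I(x\tr y)\big),
\]
and (c) follows for $\tr$. The same argument with $x\tr^{-1}y$ defines $\tr^{-1}$ and proves (c) for it.

All these isotopies can be made to miss the core arcs of any further marks.
\end{proof}

\begin{lemma}\label{decomp}
These operations make $C$ a quandle. For a colouring $\rho$ of $S$, let $V(S,\rho)$ be the map with marks $(q_i,\rho(q_i))$, where $q_1,\dots,q_m$ generate $Q(S)$. Then $V(S,\rho)$ is independent of the generators, and
\[
V(S)=\sum_\rho V(S,\rho).
\]
A further mark $(q,c)$ leaves $V(S,\rho)$ unchanged if $c=\rho(q)$, and gives zero otherwise.
\end{lemma}

\begin{proof}
Fix generators $q_i$ and colours $c_i$ such that $T=V(S;q_1,c_1;\dots;q_m,c_m)$ is nonzero. Call $q$ \emph{determined} if there is a colour $\rho(q)$ such that adding $(q,c)$ with $c\neq\rho(q)$, together with any other marks, gives zero. By (a) and $T\neq0$, this colour is unique, and adding $(q,\rho(q))$ leaves $T$ unchanged.

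The generators are determined, by (b). Suppose that $q$ and $r$ are determined. Use (a) to insert marks at $q$ and $r$, and apply (c). This shows that $q\tr^{\pm1}r$ is determined, with colour $\rho(q)\tr^{\pm1}\rho(r)$. So $q_i\mapsto c_i$ extends to a map $\rho\colon Q(S)\to C$ which respects both operations.

Take $S$ to be three split unknotted spheres. Then $T=\eps(c_1)\eps(c_2)\eps(c_3)$ is never zero, so any three elements of $C$ are the images of the generators of a free quandle under such a map. The quandle axioms are identities in at most three variables, so they hold in $C$.

For general $S$, expand $V(S)$ at the generators using (a). We have shown that only colourings contribute. The assertion about a further mark was proved above when $T\ne0$; for a given colouring $\rho$ the same induction works without that assumption. Independence of the generators follows by marking two generating sets at once.
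\end{proof}

It follows that the maps $V(S,\rho)$ respect split unions. Two of them compose to the map of the glued colouring if the colourings agree on the common link, and to zero otherwise. In particular the $V(\id_L,\sigma)$ are orthogonal idempotents with sum $1$. We define $V(L,\sigma)$ to be their images.

\begin{lemma}\label{bordism}
The function $\eps$ is constant on orbits, and $V(S,\rho)/w(S,\rho)$ depends only on the bordism class of $(S,\rho)$.
\end{lemma}

\begin{proof}
Let $S^+$ be obtained from $S$ by attaching a tube. Pull the middle of its core arc out to the far region, so that the two halves represent $q,q'\in Q(S)$. Then $S^+$ is $S(q,q')$ preceded by the standard annulus. The natural map $Q(S)\to Q(S^+)$ is onto, and it imposes the single relation $q=q'$. Let $\rho^+$ be a colouring of $S^+$, and $\rho$ its pullback to $S$. Marking generators of $Q(S)$ and using \eqref{neck} and Lemma \ref{decomp}, we find
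\begin{equation}\label{tube}
V(S^+,\rho^+)=\eps(\rho(q))^{-1}\,V(S,\rho).
\end{equation}

Apply this to three split spheres with generators $x,y,z$ coloured $a,a,b$. The pairs $(x,y)$ and $(x\tr z,y\tr z)$ describe the same tube, and $V(S,\rho)\neq0$. Hence $\eps(a)=\eps(a\tr b)$. So $w$ is defined. A tube lowers the Euler characteristic by two, so \eqref{tube} says that it preserves $V/w$. Adding a small unknotted sphere also preserves $V/w$: move it to the far region, where it multiplies both $V$ and $w$ by $\eps(c)$, with $c$ its colour.

Given a coloured bordism, perturb it so that the last coordinate is a Morse function with distinct critical values. Between critical values, the coloured slices change by isotopy. At a critical point of index $0$ a small unknotted sphere appears. At one of index $1$ a tube is attached, and the colourings on the two sides are related as $\rho$ and $\rho^+$ are. Indices $3$ and $2$ give the inverse moves. So $V/w$ has the same value at both ends.
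\end{proof}

\begin{proof}[Proof of Theorem \ref{ss}]
For closed surfaces, $\theta[F,\rho]=V(F,\rho)/w(F,\rho)$ is a well defined multiplicative function on $\Omega(C)$ with $\theta[\emptyset]=1$. Since $\Omega(C)$ is a group, $\theta$ takes values in $\C^\times$. Lemma \ref{decomp} now gives (2).

By Lemmas \ref{inverse} and \ref{bordism}, every $V(S,\rho)$ is an isomorphism from $V(L,\rho|_L)$ to $V(L',\rho|_{L'})$. A colouring $\sigma$ of $L$ extends over the bent cylinder $\eta$, inducing a colouring $\sigma^*$ of $L^*$. Therefore
\[
V(L,\sigma)\otimes V(L^*,\sigma^*)\cong V(\emptyset)=\C,
\]
which proves (1).
\end{proof}

\begin{rem}
The theorem covers the invariants obtained, as in \cite{BL}, from a braided monoidal $2$--category with duals, provided it is finite semisimple over $\C$ with simple unit. Links are then sent to objects of the symmetric fusion category $\mathrm{End}(\mathbf 1)$, which has a fibre functor to super vector spaces \cite{De}. The unknot is sent to the internal endomorphism algebra of an object in a semisimple module category. Such an algebra is separable \cite{DSS}, and so is its image under the fibre functor.
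\end{rem}

\section{Positive invariants}

We now start from a numerical invariant, with no functor given and no finiteness assumed. The result has the shape of the theorem of Freedman, Lov\'asz and Schrijver \cite{FLS}, which characterises weighted counts of graph homomorphisms by reflection positivity and a bound on ranks.

\begin{thm}\label{main}
An invariant is multiplicative and positive if and only if it equals $Z_{C,\eps,\theta}$ for some finite quandle $C$, with $\eps>0$ and $|\theta|=1$.
\end{thm}

The functor will be supplied by the theorem of Doplicher and Roberts \cite{DR,Mu}: a symmetric $C^*$--tensor category with duals, direct sums and subobjects, in which $\mathrm{End}(\mathbf 1)=\C$, has a symmetric tensor $*$--functor to finite dimensional super Hilbert spaces. McNamara and Wang \cite{MW} carry out a reconstruction of this kind for reflection positive partition functions of closed manifolds.

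\begin{lemma}\label{gns}
Let $Z$ be multiplicative and positive. Let $H(L)$ be the Hilbert space obtained from combinations of fillings of $L$ and the form \eqref{pairing}. Then $H$ is a unitary functor and each $H(L)$ is finite dimensional. There is a link theory $V$ with values in super Hilbert spaces such that $V(\ov S)=V(S)^*$, and $V=Z$ on closed surfaces.
\end{lemma}

\begin{proof}
Let $f$ be a linear combination of cobordisms $L\to L'$, and $K$ any link. Then $f\sqcup\id_K$ acts on combinations of fillings of $L\sqcup K$, with formal adjoint $\ov f\sqcup\id_K$. We bound this action independently of $K$.

Put $f^\sharp=(f\sqcup\id_{L^*})\circ\eta$ and $E=\id_{L'}\sqcup\ev\sqcup\id_K$. For a combination $v$ of fillings of $L\sqcup K$, straightening the bent cylinders gives
\[
(f\sqcup\id_K)\circ v=E\circ(f^\sharp\sqcup v).
\]
By multiplicativity, $\|f^\sharp\sqcup v\|=\|f^\sharp\|\,\|v\|$, and $E\circ\ov E$ acts as the scalar $d=Z(\ev\circ\ov\ev)\ge0$. So $\ov E$, and hence $E$, has norm at most $\sqrt d$. It follows that
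\[
\|f\|:=\sup_K\|f\sqcup\id_K\|\le\sqrt d\,\|f^\sharp\|<\infty .
\]

Divide the morphism spaces by the elements of norm zero and complete. The result is a symmetric $C^*$--tensor category with duals. A closed surface $F$ acts as the scalar $Z(F)$, so $\mathrm{End}(\emptyset)=\C$ and $\mathrm{Hom}(\emptyset,L)=H(L)$. Adjoin direct sums and subobjects and apply the theorem just quoted. This gives $V$, and $H(L)$ embeds isometrically in $V(L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
One direction is Theorem \ref{easy}. For the other, take $V$ from Lemma \ref{gns}. The comultiplication of $A=V(U)$ is adjoint to the multiplication, and the counit is adjoint to the unit. By the Frobenius relation, the multiplication operators on $A$ are closed under adjoints. So $A$ is a $C^*$--algebra, hence semisimple, and Theorem \ref{ss} gives $Z=Z_{C,\eps,\theta}$.

Multiplication by $e_c$ is self-adjoint. Thus $\eps(c)=\langle e_c,1\rangle=\|e_c\|^2>0$, and $\langle a,e_c\rangle=V(D)(ae_c)$. By the second formula, pairing an outgoing unknot with $e_c$ has the same effect as bending it into an incoming unknot and inserting $e_c$. So the adjoint of a marked map is the map of the reflected surface with the reflected marks. For a closed coloured surface this gives
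\[
\ov{\theta[F]}=\theta[\ov F]=\theta[F]^{-1}.\qedhere
\]
\end{proof}

Dropping monoidality and finite dimensionality gains nothing.

\begin{thm}\label{functors}
Let $F,F'$ be fillings of the same link, and put $x=F-F'$. Some unitary functor distinguishes $F$ from $F'$ if and only if $Z_{C,\eps,\theta}(\ov x\circ x)\neq0$ for some $C$, $\eps>0$ and $|\theta|=1$. For closed surfaces, this condition says that $Z_{C,\eps,\theta}(F)\neq Z_{C,\eps,\theta}(F')$.
\end{thm}

\begin{proof}
Let $\HH$ be a unitary functor. The closed surfaces generate a commutative unital $C^*$--algebra of operators on $\HH(\emptyset)$. Each character of this algebra is a multiplicative invariant. It is positive because $\HH(\ov y\circ y)=\HH(y)^*\HH(y)$ is a positive operator for every combination $y$ of fillings. If $\HH(x)\neq0$, some character is nonzero on $\HH(x)^*\HH(x)$, and Theorem \ref{main} applies to it. For the converse, use the functor $H$ of Lemma \ref{gns}. In the closed case, $Z(\ov x\circ x)=|Z(F)-Z(F')|^2$.
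\end{proof}

In particular, no unitary functor and no semisimple link theory distinguishes the knot of Theorem \ref{unknot} from the unknot.

\section{Exotic surfaces}

Call two fillings of $L$ \emph{homeomorphic} if a homeomorphism of $B^4$ fixing the boundary carries one to the other, respecting their orientations. Hayden and Sundberg \cite{HS} found homeomorphic fillings which induce different maps on Khovanov homology.

For closed $4$--manifolds there are well known obstacles to such behaviour. Freedman, Kitaev, Nayak, Slingerland, Walker and Wang \cite{FKNSWW} showed that unitary TQFTs agree on $s$--cobordant manifolds. Reutter \cite{Re} showed that semisimple TQFTs agree on stably diffeomorphic ones. Both arguments evaluate the theory on $3$-- and $4$--manifolds which are not available to a functor on $\LL$. Stabilising the surface by tubes, as in \cite{BS}, stays inside $\R^4$ but in general changes the knot group. We will instead extend a positive invariant to surfaces in connected sums of $S^2\times S^2$. The extension uses a technique of \cite{FKNSWW}: under a positive pairing, equalities between doubles force linear relations between the halves.

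\begin{thm}\label{exotic}
Homeomorphic fillings have the same image under every unitary functor and under every semisimple link theory.
\end{thm}

Let $X_k$ be the connected sum of $k$ copies of $S^2\times S^2$. We regard closed surfaces in $S^4$ as lying in a fixed ball of $X_k$. The first ingredient is known \cite{CK,Ga}; we recall a short derivation.

\begin{lemma}\label{stable}
If an orientation preserving homeomorphism of $S^4$ carries $F$ to $F'$, then $F$ and $F'$ are smoothly isotopic in $X_k$ for some $k$.
\end{lemma}

\begin{proof}
By uniqueness of normal bundles \cite[Section 9.3]{FQ}, we may take the homeomorphism to be a smooth bundle map near $F$. Use it to identify the boundaries, the fundamental groups $\pi$ and spin structures of the exteriors $E$ and $E'$. These have equal Euler characteristics. By Kreck's theorem \cite[Theorem 2]{Kr}, the boundary identification extends to a diffeomorphism $E\#X_k\to E'\#X_k$ for some $k$, provided $E\cup-E'$ is zero in $\Omega_4^{\mathrm{Spin}}(B\pi)$. This holds because $E\cup-E'$ is homeomorphic to the double of $E$, and in dimension four smooth spin bordism of $B\pi$ injects into topological spin bordism.

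We obtain an orientation preserving diffeomorphism of $X_k$ carrying $F$ to $F'$. By the disc theorem, its restriction to the ball containing $F$ is isotopic to the inclusion.
\end{proof}

\begin{lemma}\label{extend}
A multiplicative positive invariant $Z$ extends to an isotopy invariant of closed surfaces in $X_k$.
\end{lemma}

\begin{proof}
Let $P$ be a disjoint union of $2k$ four dimensional $2$--handles. Its attaching region $N$ is a union of solid tori. Let $i\colon N\to S^3$ describe $k$ split $0$--framed Hopf links, and let $j\colon N\to S^3$ describe the $0$--framed unlink. The interior of
\[
W=B^4\cup_i(N\times[0,1])\cup P
\]
is $X_k$ minus a point. Surfaces and their isotopies generically miss a point, so it is enough to work in $W$.

The two embeddings $i\times\id$ and $j\times\id$ of $N\times[-1,1]$ in $S^3\times[-1,1]\subset S^4$ are isotopic. To see this, shrink the intervals so that the components lie in disjoint ranges of levels. Each solid torus is a $0$--framed unknot, and it can now be moved from one position to the other independently of the rest.

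Let $L$ be a link in the interior of $N$. A cobordism $G\colon\emptyset\to L$ in $\operatorname{int}N\times[0,1]$ gives fillings $iG$ of $iL$ and $jG$ of $jL$. By the previous paragraph,
\[
\langle iG,iG'\rangle=\langle jG,jG'\rangle
\]
for any two such cobordisms. Since the forms on $H(iL)$ and $H(jL)$ are definite, $iG\mapsto jG$ is a well defined isometry on the subspace $H_0(L)\subset H(iL)$ spanned by the $iG$. Extend it by zero on the orthogonal complement to get
\[
R_L\colon H(iL)\longrightarrow H(jL).
\]
Let $T\colon L\to L'$ be a cobordism in $\operatorname{int}N\times[0,1]$. Then $H(iT)$ maps $H_0(L)$ into $H_0(L')$, and its adjoint $H(i\ov T)$ maps $H_0(L')$ into $H_0(L)$. So $H(iT)$ also respects the orthogonal complements, and
\begin{equation}\label{intertwine}
R_{L'}\,H(iT)=H(jT)\,R_L .
\end{equation}

Since $j$ describes a $0$--framed unlink, it extends to an embedding of $P$ in the opposite hemisphere of $S^4$. Fix such an extension. Let $F$ be a closed surface in the interior of $W$. Choose a level $N\times\{t\}$ transverse to $F$, meeting it in a link $L$. The part of $F$ below this level is a filling $F_-$ of $iL$. Using $j$ and its extension, the part above becomes the reflection of a filling $F_+$ of $jL$. Define
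\[
\widetilde Z(F)=\langle R_LF_-,\,F_+\rangle .
\]
By \eqref{intertwine}, applied to the part of $F$ between two levels, this is independent of $t$.

During an isotopy of $F$, a level which is transverse at one moment stays transverse for a short time. In that time $F_-$ and $F_+$ change by composition with $iT$ and $jT$, where $T$ is the trace of the isotopy of $L$. As $H(jT)$ is unitary, \eqref{intertwine} shows that $\widetilde Z(F)$ is locally constant, hence constant.

Finally, if $F\subset B^4$ then $L$ and $F_+$ are empty, and $R_\emptyset$ is the identity of $H(\emptyset)=\C$. So $\widetilde Z(F)=Z(F)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exotic}]
Let $F,F'$ be homeomorphic fillings and $x=F-F'$. The four closed surfaces which occur in $\ov x\circ x$ are related by orientation preserving homeomorphisms of $S^4$. By Lemmas \ref{stable} and \ref{extend}, every multiplicative positive invariant takes the same value on all four, so it vanishes on $\ov x\circ x$. Theorem \ref{functors} gives the assertion for unitary functors.

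Now let $V$ be a semisimple link theory, with quandle $C$. By \eqref{squares}, $v_\sigma(F)=v_\sigma(F')$ for every $\sigma$ whenever $\eps>0$ and $|\theta|=1$. The number $v_\sigma(F)$ is the value at $(\sqrt\eps,\theta)$ of an element of the group ring of $\Z^n\times\Omega(C)$, where $n$ is the number of orbits of $C$. Positive characters of the first factor and unitary characters of the second separate the elements of this ring. So $v_\sigma(F)=v_\sigma(F')$ also for the weights belonging to $V$.

For those weights, the coloured cobordism $\ov{G_\sigma}$ induces an isomorphism $V(L,\sigma)\to\C$. It carries the $\sigma$--component of $V(F)$ to $w(\ov{G_\sigma})\,v_\sigma(F)$, and likewise for $F'$. If $\sigma$ extends over no filling, both components are zero. Hence $V(F)=V(F')$.
\end{proof}

\begin{rem}
The assertion for unitary functors needs only Lemmas \ref{gns}, \ref{stable} and \ref{extend} and the character argument in Theorem \ref{functors}. None of these uses the orientation of the surfaces. So it also holds for unoriented links and surfaces, and applies to the exotic non-orientable surfaces in $S^4$ of Finashin, Kreck and Viro \cite{FKV}.
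\end{rem}

\begin{rem}
In the language of \cite{MWW}, Lemma \ref{extend} is a non-vanishing statement for the empty skein in $X_k$. For rational Khovanov homology the skein module of $S^2\times S^2$ is zero \cite{RW,SZ}. By Theorem \ref{exotic} and \cite{HS}, the Khovanov cobordism maps cannot be recovered from any unitary functor.
\end{rem}

\section{Problems}

{\bf Problem 1}\quad Does Theorem \ref{exotic} extend to positive invariants for which the cobordisms act by unbounded operators? Such an invariant cannot be multiplicative. Our proof of \eqref{intertwine} needs boundedness.
\medskip

\noindent{\bf Problem 2}\quad Classify the multiplicative positive invariants of unoriented surfaces. We expect quandles with an involution to replace quandles.
\medskip

\noindent{\bf Problem 3}\quad Which pairs of $2$--knots with residually finite groups are separated by the invariants \eqref{sum}?
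\medskip

\noindent{\bf Problem 4}\quad Does some link theory distinguish the knot of Theorem \ref{unknot} from the unknot? Its unknot algebra would have to contain nonzero nilpotent elements.
\medskip

\noindent{\bf Problem 5}\quad Find the analogue of Theorem \ref{main} for submanifolds of codimension two in $\R^n$, $n\geq5$. Bordisms then have handles of intermediate index, which \eqref{neck} does not control.

\end{document}
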